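\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
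\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[Isogenies over number fields using theta series]{Isogenies of elliptic curves over number fields using traces of theta series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mazur's bound on isogenies of prime degree is expected to extend to non-CM elliptic curves over every number field. The known methods fail when the field contains the Hilbert class field of an imaginary quadratic field. We prove effective uniform bounds over infinitely many such fields for the curves parametrised by $X_0(6)$, $X_0(8)$ or $X_0(9)$. For arbitrary curves, we show that a $p$-isogeny of the problematic kind forces a fixed CM elliptic curve to have rank at least $p^{1/4-o(1)}$ over a field of bounded degree. As a consequence, Honda's conjecture on ranks implies Mazur's bound over every quadratic field, and over every number field under GRH.
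\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a number field. Is there a bound on the primes $p$ for which some elliptic curve over $F$ without complex multiplication has an $F$-rational $p$-isogeny? This is the reducible case of Serre's uniformity problem \cite{Ser72}, and Mazur \cite{Maz78} solved it for $F=\Q$. In general, the difficulty is governed by the finite set
\[
\KK(F):=\{K \text{ imaginary quadratic} \mid F \text{ contains the Hilbert class field of } K\}.
\]
When $\KK(F)$ is empty, the answer is known to be positive under the Generalised Riemann Hypothesis (GRH). In this article we develop a Chabauty method (Theorem \ref{main}) for the fields where it is not empty. One consequence is the following.

\begin{theorem}\label{thm:families}
Suppose that $\KK(F)=\{\Q(\sqrt{-3})\}$ and $M\in\{6,9\}$, or that $\KK(F)=\{\Q(i)\}$ and $M=8$. Then there is an effectively computable $c(F)$ such that, for every prime $p>c(F)$, the set $X_0(Mp)(F)$ consists of cusps and CM points.
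\end{theorem}

The three curves $X_0(M)$ have genus zero, so each case concerns infinitely many elliptic curves. There is no condition on their reduction, or on the degree of $F$. Theorem \ref{thm:adapted} is a more general statement.

To describe what the method gives without level structure, we need some notation. For an imaginary quadratic field $K$ of discriminant $-D$ and Hilbert class field $H$, fix an elliptic curve $A_K/H$ with $A_K(\C)\simeq \C/\OO_K$. For a prime $\pp$ of $K$ above a split prime $p$, let $\psi_\pp\colon G_H\to\Fp^\times$ be the character giving the Galois action on $A_K[\pp]$. Consider a $p$-isogeny over $F$, and let $\lambda\colon G_F\to \Fp^\times$ be the character of its kernel. We say that the isogeny has \emph{type $K$} if $K\in\KK(F)$, the prime $p$ splits in $K$, and $\lambda^{12}=\psi_\pp^{12}$ on $G_F$ for some $\pp\mid p$.

\begin{theorem}\label{thm:rank}
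For each $K$ and $d$ there is an effectively computable $c>0$ with the following property. If $[F:\Q]\leq d$ and a non-CM elliptic curve over $F$ has a $p$-isogeny of type $K$, then there is an extension $F'/F$ of degree at most $12D^2$ such that
\[
1+\rk A_K(F')\geq c\,\frac{p^{1/4}}{(\log p)^{1/2}}.
\]
\end{theorem}

Honda \cite{Hon60} conjectured that the rank of a fixed abelian variety over a number field grows at most linearly with the degree of the field; see \cite{PPVW} for heuristics on the boundedness of ranks.

\begin{corollary}\label{cor:honda}
Let $E/F$ be a non-CM elliptic curve with an $F$-rational isogeny of prime degree $p$.
\begin{itemize}
\item[(i)] Assume Honda's conjecture for the curves $A_K$ with $K\in\KK(F)$. If $F$ is quadratic, or if GRH holds, then $p$ is bounded in terms of $F$.
\item[(ii)] Let $N_E$ be the norm of the conductor of $E$. If $F$ is quadratic, or if the isogeny has type $K$ for some $K$, then unconditionally $p\ll_{F,\epsilon}(\log 2N_E)^{4+\epsilon}$ for every $\epsilon>0$.
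\end{itemize}
\end{corollary}

We stress that we do not answer the opening question unconditionally for all elliptic curves: without level structure, our uniform bound depends on Honda's conjecture.

The role of $\KK(F)$ was discovered by Momose \cite{Mom95}, who classified the characters $\lambda$ that can occur for large $p$. He deduced a positive answer for all quadratic fields except the nine imaginary ones of class number one. Larson and Vaintrob \cite{LV14a} gave an effective classification, and Banwait and Derickx \cite{BD25} made it algorithmic. Under GRH, only the isogenies of type $K$ survive. These cannot be excluded by studying $\lambda$, because $A_K$ itself has one for every split $p$. As far as we know, the bounds previously available for them either impose a condition on the reduction of $E$ or depend on $E$. Isogeny estimates \cite{MW90,GR14} bound $p$ by a power of the height of $E$, and GRH gives a bound logarithmic in $N_E$ \cite{Ser81,LV14b}.

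Our main observation is that a $p$-isogeny of type $K$, together with a cyclic $D$-isogeny, gives a point on a twist of $X_1(Dp)$ that has a large supply of rational maps to the \emph{fixed} curve $A_K$. Playing many maps against a small rank is the idea of Dem'janenko \cite{Dem66} and Manin \cite{Man69}. Manin used degeneracy maps to bound $p^n$-isogenies for fixed $p$. Our maps come from binary theta series, and their number grows with $p$. The periods of these series were studied by Hecke \cite{Hec28}, the corresponding factors of modular Jacobians by Shimura \cite{Shi71}, and the resulting parametrisations of CM curves by Gonz\'alez and Lario \cite{GL11}. We construct the maps directly, as we need to control their dependence on $p$.

We then bound the height of the point using annihilating differentials in the sense of Chabauty and Coleman \cite{Col85}. We use them at many places at once, as in the $G$-function method \cite{Bom81}, and we exploit the principle that relations in a Mordell--Weil group have small coefficients \cite{Mas88}. Finally, following Bilu and Parent \cite{BP11}, we compare the height bound with an isogeny estimate.

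\section{A Chabauty theorem for isogenies of type $K$}
In this section we fix $K$, a short Weierstrass equation for $A:=A_K$, and an integer $d$. All implied constants, and the constants $c,c_0,c_1,\ldots$, are effectively computable and depend only on these data.

\subsection{Complex multiplication and modular curves}
We regard $\Qbar$ as a subfield of $\C$ and write $e(z)=e^{2\pi iz}$. Write $\OO_K=\Z[\vartheta]$ with $\mathrm{Im}(\vartheta)=\sqrt{D}/2$. Let $\eps$ be the quadratic character modulo $D$ attached to $K$, so that $\eps(-1)=-1$. The invariant differential $\omega$ of $A$ has period lattice $\Omega\OO_K$ for some $\Omega\in\C^\times$, and we let $a\in\OO_K$ act so that $[a]^*\omega=a\omega$. We denote the absolute logarithmic Weil height by $h$ and the N\'eron--Tate height on $A$ by $\hat h$.

Let $p=\pp\overline{\pp}$ be a prime that splits in $K$, and put $N=Dp$. The product $\psi_\pp\psi_{\overline\pp}$ is the mod $p$ cyclotomic character $\chi_p$.

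Let $X/\Q$ be the model of $X_1(N)$ that classifies pairs $(E,i)$ with $i\colon\mu_N\hookrightarrow E$. On this model the cusp $\infty$ and its local parameter $q$ are defined over $\Q$. We write $x_q$ for the point $(\mathbb{G}_m/q^{\Z},\,\mu_N\subset\mathbb{G}_m)$, so that $\tau$ in the upper half plane corresponds to $x_{e(\tau)}$. The diamond operator $\langle u\rangle(E,i)=(E,ui)$ is defined over $\Q$, and is induced by any $\left(\begin{smallmatrix} r&*\\ t&u\end{smallmatrix}\right)\in\Gamma_0(N)$.

\subsection{Logarithms and cusps}
Let $F\supset H$ be a number field. For each place $v$ of $F$, we normalise $|\cdot|_v$ to extend a standard absolute value of $\Q$, and put $d_v=[F_v:\Q_v]/[F:\Q]$. We fix an embedding $\iota_v\colon\Qbar\to\C_v$ inducing $v$, where $\C_v$ is the completed algebraic closure of $F_v$.

By a \emph{logarithm} of a point $P\in(\iota_vA)(\C_v)$ we mean a value of $\int_0^P\iota_v\omega$. For infinite $v$ it is well defined up to periods. For finite $v$ it is unique, is $\OO_K$-linear in $P$ via $\iota_v$, and vanishes on torsion points.

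\begin{lemma}\label{tiny}
Let $\Phi\colon X\to A$ be a morphism over $\Qbar$ with $\Phi(\infty)=0$, and write $\Phi^*\omega=\dd\big(\sum_{n\geq1}a_nq^n\big)$. For every $v$ and every $q\in\C_v$ with $0<|q|_v<1$, the series $\sum_n\iota_v(a_n)q^n$ converges to a logarithm of $(\iota_v\Phi)(x_q)$.
\end{lemma}
\begin{proof}
The map $q\mapsto(\iota_v\Phi)(x_q)$ extends analytically to the open unit disc and sends $0$ to $0$. This settles the infinite places. For finite $v$, the curve $\iota_vA$ has good reduction over $\C_v$, so its Berkovich space consists of the residue discs and one point whose residue curve has genus one. By L\"uroth's theorem, no point of the unit disc maps to that point. By connectedness, the unit disc maps into the residue disc of $0$. There the logarithm is an analytic function with differential $\iota_v\omega$.
\end{proof}

Let $E/F$ be an elliptic curve with a $G_F$-stable cyclic subgroup $C$ of order $k$. Define $y_v(E,C)$ to be the maximum of $-\log|q|_v$ over all $q$ with $0<|q|_v<1$ and
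\[
(E,C)\simeq(\mathbb{G}_m/q^\Z,\mu_k) \text{ over }\C_v,
\]
and to be $0$ if there is no such $q$. Put $h_\infty(E,C)=\sum_vd_v\,y_v(E,C)$.

When $C=C_D\oplus C_p$ has order $N$, we write $E'=E/C_p$, and $C'$ for the image of $C_D\oplus E[p]$ in $E'$. Applying this operation twice returns $(E,C)$.

\begin{lemma}\label{cuspheight}
We have $h(j(E))\ll 1+h_\infty(E,C)+p\,h_\infty(E',C')$.
\end{lemma}
\begin{proof}
The completion of $X_0(D)/\Z$ along the cusp $\infty$ is $\mathrm{Spf}\,\Z[[q]]$ \cite[Chapter 10]{KM85}. So for finite $v$, the function $y_v(E,C_D)$ is the local height for the divisor $\infty$ given by this model. For infinite $v$, it equals $-\log|q|_v$ near $\infty$ and is bounded elsewhere. Hence $h_\infty(E,C_D)$ is a Weil height for an ample divisor on the fixed curve $X_0(D)$, and $h(j(E))\ll 1+h_\infty(E,C_D)$.

Now suppose that $(E,C_D)\simeq(\mathbb{G}_m/q^\Z,\mu_D)$ over $\C_v$. Either $C_p=\mu_p$, or $C_p$ is generated by a $p$th root $q'$ of $q$. In the second case $(E',C')\simeq(\mathbb{G}_m/q'^{\,\Z},\mu_N)$. Therefore $y_v(E,C_D)\leq y_v(E,C)+p\,y_v(E',C')$.
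\end{proof}

\subsection{An overview of the method}
Let $L=H(A[\pp])$. To each $\kappa\in\OO_L$ we attach a morphism $\Phi_\kappa\colon X\to A$, by integrating a trace of theta series. Galois acts on these morphisms through diamond operators and the character $\psi_\pp$. If $x\in X(\Qbar)$ comes from an isogeny of type $K$, then this cancels the Galois action on $x$, and all the points $\Phi_\kappa(x)$ lie in a single group $A(F)$ with $F$ of bounded degree.

If $A(F)$ has small rank, then most $\kappa$ give differentials that annihilate $x$. They are cut out by a few equations $\Tr_{L/K}(w_j\kappa)=0$, and the height of $w_j$ is only \emph{logarithmic} in $p$ and in the height of $x$. At a place where $x$ is near a cusp above $\infty$, the integrals of these differentials are given by $q$-expansions. Most of the theta series vanish to order comparable with $p$ at that cusp, and this makes a determinant in the conjugates of the $w_j$ very small. The product formula then bounds $h_\infty$.

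\subsection{The main theorem}
\begin{theorem}\label{main}
There is a constant $c>0$ with the following property. Let $F\supset H$ have degree at most $d$ over $\Q$. Let $E/F$ be a non-CM elliptic curve with a $G_F$-stable cyclic subgroup $C$ of order $N=Dp$, and let $\nu\colon G_F\to(\Z/N\Z)^\times$ be the character of $E[N]/C$. Put $R=d+\rk A(F)$.
\begin{itemize}
\item[(1)] Assume that $\eps(\nu(g))\,\nu(g)\equiv\psi_\pp(g) \bmod p$ for all $g\in G_F$.
\item[(2)] Assume that $R\leq cp/\log p$.
\end{itemize}
Then $h(j(E))\ll R^2\log p$.
\end{theorem}

The proof is given in Section \ref{proofsec}.

\begin{remark}\label{symmetry}
Since $\eps(-1)=-1$, the character $\eps(\nu)\nu \bmod p$ is unchanged by quadratic twists of $E$. Moreover, if $(E,C)$ satisfies (1), then $(E',C')$ satisfies (1) with $\overline\pp$ in place of $\pp$. Indeed, its character is $\nu$ modulo $D$ and $\chi_p/\nu$ modulo $p$.
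\end{remark}

\begin{remark}
We need no quotient of rank zero and no non-vanishing of $L$-values. This is why the field $F$ can be arbitrary.
\end{remark}

\subsection{Traces of theta series}
Let $T$ be the component of $\Omega/p\in A[p]=A[\pp]\oplus A[\overline\pp]$ in $A[\pp]$, and let $L=H(T)$. Denote by $\Sigma$ the set of embeddings $L\to\Qbar$ fixing $K$, and put $\|\kappa\|=\max(1,\max_{\sigma\in\Sigma}|\sigma\kappa|)$ for $\kappa\in L$.

For $\sigma\in\Sigma$, we use $\sigma\omega$ to identify the complex points of $A_\sigma:=\sigma A$ with $\C/\Lambda_\sigma$. The lattice $\Lambda_\sigma$ depends only on $\sigma|_H$. It carries the unimodular alternating form $\langle z,w\rangle=\mathrm{Im}(\overline zw)/\mathrm{area}(\Lambda_\sigma)$, and the quadratic form $\langle z,\vartheta z\rangle$, which is integral of discriminant $-D$ and proportional to $|z|^2$. Define
\[
n(z):=p\langle z,\vartheta z\rangle \quad\text{and}\quad \alpha(z):=pz/\Omega.
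\]
Then $n$ is an integral form of discriminant $-D$ on $\pp^{-1}\Lambda_\sigma$. For $b\in\Fp^\times$, let $S(\sigma,b)\subset\pp^{-1}\Lambda_\sigma$ be the coset of $\Lambda_\sigma$ that represents the point $b\,\sigma T$.

For $z\in S(\sigma,b)$, multiplication by $\alpha(z)$ induces an isogeny $f_z\colon A\to A_\sigma$ of degree $p\,n(z)$. It satisfies $f_z^*(\sigma\omega)=\alpha(z)\omega$, so $\alpha(z)$ is algebraic. As $f_z(\Omega/p)=z$, the map $z\mapsto f_z$ is a bijection
\begin{equation}\label{dictionary}
S(\sigma,b)\longrightarrow\{f\colon A\to A_\sigma \mid f(T)=b\,\sigma T,\ f(A[\overline\pp])=0\}.
\end{equation}

\begin{lemma}\label{counting}
Fix $b\in\Fp^\times$.
\begin{itemize}
\item[(i)] We have $p\ll\#\Sigma\ll p$. For $Y\geq1$, there are $O(Y)$ pairs $(\sigma,z)$ with $z\in S(\sigma,b)$ and $n(z)\leq Y$.
\item[(ii)] There are $\sigma_*\in\Sigma$ and $z_*\in S(\sigma_*,b)$ with $n(z_*)=1$. If $p\geq13$, then every other $z\in S(\sigma_*,b)$ has $n(z)\geq p/2$.
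\item[(iii)] For $z\in S(\sigma,b)$, the numbers $\alpha(z)$ and $p\,n(z)/\alpha(z)$ have bounded denominators. For any embedding $\iota$ of $\Qbar$ in any $\C_v$, we have $(p\,n(z))^{-1}\ll|\iota\alpha(z)|_v\ll p\,n(z)$.
\end{itemize}
\end{lemma}
\begin{proof}
By the theory of complex multiplication \cite[Chapter II]{Sil94}, $G_K$ acts transitively on the isomorphism classes of pairs consisting of a curve with CM by $\OO_K$ and a generator of its $\pp$-torsion. So $(p-1)/6\leq\#\Sigma\leq[H:K](p-1)$. There are finitely many classes of forms of discriminant $-D$, so each lattice $\pp^{-1}\Lambda_\sigma$ has $O(Y)$ elements with $n(z)\leq Y$. Since $\sigma|_H$ and $z$ determine $\sigma$, this proves (i).

By transitivity, some pair $(A_{\sigma_*},b\,\sigma_*T)$ is isomorphic to $(\C/\pp,1)$, and this gives $z_*$. Any other $z$ in the coset has $n(z-z_*)\geq p$, and hence $n(z)\geq(\sqrt p-1)^2\geq p/2$.

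For (iii), pass to a fixed number field over which all conjugates of $A$ have good reduction. Isogenies pull back integral differentials to integral differentials. Applied to $f_z$ and its dual, this gives the statement on denominators, and with it the bounds at finite places. At infinite places, $|\iota\alpha(z)|^2/\deg f_z$ is the ratio of the areas of two period lattices taken from a fixed finite set.
\end{proof}

The periods of our theta series will be expressed through Eisenstein numbers of weight one.

\begin{lemma}\label{eisenstein}
There is a positive integer $c_0$ such that the following holds. Let $Z\in A_\sigma[k]$ be non-zero, and view it as a coset of $\Lambda_\sigma$. Then the limit
\[
E_1(Z):=\lim_{y\to0^+}\sum_{z\in Z}\frac{e^{-y|z|^2}}{z}
\]
exists, $c_0kE_1(Z)$ is an algebraic integer, and $gE_1(Z)=E_1(gZ)$ for all $g\in G_K$.
\end{lemma}
\begin{proof}
By Poisson summation, the derivative of the sum with respect to $y$ decays rapidly as $y\to0$. So the limit exists. By a Mellin transform, it is the value at $s=0$ of the continuation of $\sum z^{-1}|z|^{-2s}$. This value is $\zeta(z)-\eta(z)$ for any $z\in Z$, where $\zeta$ is the Weierstrass zeta function and $\eta$ is the $\mathbb{R}$-linear extension of its quasi-period map \cite[Chapters VI and VIII]{Wei76}.

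Let $f$ be a function with divisor $k(Z)-k(0)$. Expressing it in terms of the Weierstrass sigma function, we find
\[
f=\text{constant}\cdot w^{-k}\big(1-kE_1(Z)w+\cdots\big),
\]
where $w$ is the formal coordinate at $0$ with $\dd w=\sigma\omega$. Hence $E_1(Z)$ is algebraic and Galois equivariant.

For integrality, take a smooth model of $A_\sigma$ at a finite place, with formal parameter $s$. Up to a constant, $s^kf$ is either a unit in the ring of integral power series, or such a unit times $(s-s(Z))^k$. The second case occurs when $Z$ lies in the formal group, and then $s(Z)$ divides $k$. In both cases, the ratio of the linear to the constant coefficient of $s^kf$ is integral. Passing from $s$ to $w$ introduces a denominator that depends only on $(A,\omega)$.
\end{proof}

Put $m=c_0pN^2$. For $\kappa\in\OO_L$, $b\in\Fp^\times$ and $q=e(\tau)$, define
\begin{equation}\label{series}
\Phi_{\kappa,b}(\tau):=m\Omega\sum_{\sigma\in\Sigma}\sigma(\kappa)\sum_{z\in S(\sigma,b)}\frac{q^{n(z)}}{z}
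=mp\sum_{\sigma\in\Sigma}\sigma(\kappa)\sum_{z\in S(\sigma,b)}\frac{q^{n(z)}}{\alpha(z)}.
\end{equation}

\begin{proposition}\label{maps}
Modulo $\Omega\OO_K$, the series \eqref{series} defines a morphism $\Phi_{\kappa,b}\colon X\to A$ over $\Qbar$. It sends $\infty$ to $0$, depends $\OO_K$-linearly on $\kappa$, and satisfies
\begin{itemize}
\item[(i)] $\Phi_{\kappa,-b}=-\Phi_{\kappa,b}$ and $\Phi_{\kappa,b}\circ\langle u\rangle=\eps(u)\Phi_{\kappa,b/u}$,
\item[(ii)] $g\Phi_{\kappa,b}=\Phi_{\kappa,b/\psi_\pp(g)}$ for $g\in G_H$, and
\item[(iii)] $\deg\Phi_{\kappa,b}\leq(p\|\kappa\|)^{O(1)}$.
\end{itemize}
\end{proposition}
\begin{proof}
The quadratic lattice $(\Lambda_\sigma,n)$ has discriminant $-p^2D$ and level $N$, and its dual contains $\pp^{-1}\Lambda_\sigma$. For a coset $S$ of $\Lambda_\sigma$ in the dual, put $\theta_S=\sum_{z\in S}\overline z\,e(n(z)\tau)$. We use the classical transformation laws \cite[\S4.9]{Miy89}. Each $\theta_S$ is a cusp form of weight $2$, and $\mathrm{SL}_2(\Z)$ acts on the vector $(\theta_S)_S$ by unitary matrices. If $n$ is integral on $S$, then
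\[
\theta_S|_2\gamma=\eps(u)\,\theta_{rS}\quad\text{for }\gamma=\begin{pmatrix}r&*\\ t&u\end{pmatrix}\in\Gamma_0(N),
\]
where $rS$ is the multiple in the discriminant group.

Write $G_b=\Phi_{\kappa,b}/(m\Omega)$, a function on the upper half plane. Since $n(z)/z$ is proportional to $\overline z$, its derivative is a linear combination of the $\theta_{S(\sigma,b)}$. So $G_b$ has a limit at each cusp, and
\begin{equation}\label{cocycle}
G_b(\gamma\tau)=\eps(u)G_{rb}(\tau)+G_b(r/t).
\end{equation}
We claim that $mG_b(r/t)\in\OO_K$. We may assume that $t>0$.

Split $S(\sigma,b)$ into cosets of $t\Lambda_\sigma$. After division by $t$, these become the points $Z\in A_\sigma[pt]$ with $tZ=b\,\sigma T$. For $z/t\in Z$ we have
\[
e(n(z)/t)=e\big(pt\langle z/t,\vartheta z/t\rangle\big)=e_{pt}(Z,\vartheta Z),
\]
where $e_{pt}$ is the Weil pairing with a suitable fixed sign convention. Letting $\tau$ tend vertically to $r/t$, we obtain
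\[
G_b(r/t)=\frac1t\sum_{\sigma\in\Sigma}\sigma(\kappa)\sum_{tZ=b\,\sigma T}e_{pt}(Z,\vartheta Z)^r\,E_1(Z).
\]
By Lemma \ref{eisenstein}, $G_K$ permutes the terms of this sum, and $c_0pt^2G_b(r/t)\in\OO_K$.

It remains to replace $t$ by $N$. The matrix $\left(\begin{smallmatrix}1&0\\ N&1\end{smallmatrix}\right)$ changes $G_b$ by a constant, which is zero because the matrix fixes a cusp. So $G_b(r/t)=G_b(r/(t+Nr))$. The integers $t$ and $t+Nr$ have greatest common divisor $N$, and the claim follows.

Equation \eqref{cocycle} now shows that $\Phi_{\kappa,b}$ descends to a holomorphic map $X(\C)\to A(\C)$ satisfying (i). A morphism sending $\infty$ to $0$ is determined by the $q$-expansion of the pullback of $\omega$. Ours has algebraic coefficients, so it is defined over $\Qbar$. If $g\in G_H$ and $f$ belongs to the right-hand side of \eqref{dictionary} for $(\sigma,b)$, then $gf$ belongs to it for $(g\sigma,b/\psi_\pp(g))$, because $gT=\psi_\pp(g)T$. Applying $g$ to the coefficients of the second series in \eqref{series} therefore gives (ii).

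For (iii), note that $\mathrm{Im}(\tau)^2\sum_S|\theta_S(\tau)|^2$ is $\mathrm{SL}_2(\Z)$-invariant. The non-zero values of $n$ on the dual lattice are at least $1/N$, so estimating term by term bounds this function by $p^{O(1)}$ when $\mathrm{Im}(\tau)\geq\sqrt3/2$. The same bound then holds everywhere. Since $X$ has hyperbolic area $O(N^2)$, we get $\int_X|\Phi_{\kappa,b}^*(\omega\wedge\overline\omega)|\leq(p\|\kappa\|)^{O(1)}$. This integral is a fixed multiple of the degree.
\end{proof}

We abbreviate $\Phi_{\kappa,1}$ to $\Phi_\kappa$.

\begin{corollary}\label{rational}
Let $(E,C)$ satisfy condition (1) of Theorem \ref{main}, and let $x=(E,i)\in X(\Qbar)$ with $i(\mu_N)=C$. Then $\Phi_\kappa(x)\in A(F)$ for all $\kappa\in\OO_L$.
\end{corollary}
\begin{proof}
For $g\in G_F$, the Weil pairing shows that $gx=\langle\nu(g)^{-1}\rangle x$. By Proposition \ref{maps},
\[
g\big(\Phi_\kappa(x)\big)=\eps(\nu(g))\,\Phi_{\kappa,\,\nu(g)/\psi_\pp(g)}(x)=\eps(\nu(g))\,\Phi_{\kappa,\,\eps(\nu(g))}(x)=\Phi_\kappa(x).\qedhere
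\]
\end{proof}

\subsection{Lemmas to control the heights}
Only the logarithms of the bounds in this subsection enter the proof, so any polynomial dependence on $p$ is sufficient.

\begin{lemma}\label{upperbound}
For $\kappa\in\OO_L$ and $x\in X(\Qbar)$ with $j(x)\neq0,\infty$, we have
\[
\hat h(\Phi_\kappa(x))\leq(p\|\kappa\|)^{O(1)}\big(1+h(j(x))\big).
\]
\end{lemma}
\begin{proof}
We may assume that $\Phi_\kappa$ is non-constant and that $\Phi_\kappa(x)$ is not torsion. Let $s\in H(A)$ be the standard formal parameter of the Weierstrass equation; its poles are $2$-torsion points. Put $f=s\circ\Phi_\kappa$. The degrees $\delta_1$ of $f$ and $\delta_2$ of $1/j$ on $X$ are at most $(p\|\kappa\|)^{O(1)}$.

There is a non-zero polynomial $P$ of bidegree at most $(\delta_1,\delta_2)$ with $P(1/j,f)=0$. For any polynomial $P$ of such bidegree, $P(1/j,f)$ has at most $2\delta_1\delta_2$ poles. So it vanishes exactly when its first $2\delta_1\delta_2+1$ coefficients at $\infty$ do. This is a linear system in the coefficients of $P$.

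The $q$-expansion of $f$ is obtained by substituting \eqref{series} into the exponential of the formal group of $A$. By Lemma \ref{counting}, the $n$th coefficient of \eqref{series} has denominator $O(n)$, and its conjugates are at most $(pn\|\kappa\|)^{O(1)}$ in absolute value. The $n$th coefficients of the exponential and of $1/j$ have denominators and conjugates at most $(2n)^{O(n)}$. The entries of our system thus have a common denominator and conjugates bounded by $\exp((p\|\kappa\|)^{O(1)})$. Cramer's rule gives a non-zero solution with $h(P)\leq(p\|\kappa\|)^{O(1)}$.

By Gelfond's inequality \cite[\S1.6]{BG06}, we may take $P$ irreducible. Then $P(1/j(x),\,\cdot\,)$ is a non-zero polynomial with root $f(x)$, so
\[
h(f(x))\leq h(P)+\delta_1h(j(x))+O(\delta_1+\delta_2).
\]
Finally, $\hat h(\Phi_\kappa(x))\ll1+h(f(x))$.
\end{proof}

We shall use Banaszczyk's transference theorems \cite[Theorems 2.1 and 2.2]{Ban93} in the following form. Let a Euclidean lattice of rank $k$ have no non-zero vector of length less than $\delta$. Then its dual has $k$ independent vectors of length at most $k/\delta$, and has covering radius at most $k/\delta$.

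\begin{lemma}\label{traceforms}
There is a positive integer $c_1$ such that the following holds. Let $\ell\colon\OO_L\to\OO_K$ be $\OO_K$-linear, and suppose that $|\ell(\kappa)|\leq(p\|\kappa\|)^{O(1)}B$ for all $\kappa$, where $B\geq1$. Then $c_1p\,\ell(\kappa)=\Tr_{L/K}(w\kappa)$ for some $w\in\OO_L$ with $\|w\|\leq p^{O(1)}B$.
\end{lemma}
\begin{proof}
The degree of $L/H$ divides $p-1$, so this extension is tame above $p$. Elsewhere it ramifies only at bad primes of $A$, with ramification index at most $24$ because $A$ has potentially good reduction. So the different of $L/\Q$ divides $c_1p$ for some $c_1$, and $w\in\OO_L$ exists.

View $\OO_L$ as a lattice in $\C^\Sigma$. Its dual is twice the complex conjugate of the inverse different, and so has no non-zero vector of length less than $1/(c_1p)$. Hence the covering radius of $\OO_L$ is at most some $r$ with $1\leq r\leq p^{O(1)}$. Let $|w|$ be the Euclidean length of $w$. The linear form $u\mapsto\sum_\sigma\sigma(w)u_\sigma$ takes the value $2r|w|$ at a vector of length $2r$. Choose $\kappa\in\OO_L$ within distance $r$ of that vector. Then $\|\kappa\|\leq3r$ and $r|w|\leq|\Tr_{L/K}(w\kappa)|\leq p^{O(1)}B$.
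\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofsec}
Put $\mathsf h=1+h(j(E))+h(j(E'))$. The main task is to prove that
\begin{equation}\label{goal}
h_\infty(E,C)\ll\frac{R^2\log(p\mathsf h)}{p}.
\end{equation}
Choose $x$ as in Corollary \ref{rational}, and write $y_v=y_v(E,C)$.

Put $Y=p/(c_2R)$. Given $b\in\Fp^\times$, call $\sigma\in\Sigma$ \emph{$b$-low} if $n(z)<Y$ for some $z\in S(\sigma,b)$. By Lemma \ref{counting} (i), we can choose $c_2\geq2$ such that, for each $b$, the proportion of $b$-low embeddings is at most $1/(2R)$.

Call a place $v$ \emph{close} if $y_v\geq c_3(\log p)/Y$, where $c_3\geq1$ will be chosen below independently of $c$. We take $c$ so small that condition (2) implies $p\geq13$, $Y\geq2$ and $c_3(\log p)/Y\leq(\log2)/d$. At a finite place with $y_v>0$ we have $y_v=\log|j(E)|_v\geq(\log2)/d$, so that place is close. Consequently,
\begin{equation}\label{closeplaces}
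h_\infty(E,C)\leq\sum_{v\text{ close}}d_vy_v+\frac{c_3\log p}{Y}.
\end{equation}
Note also that $y_v\geq1/p$ at each close place.

For close $v$, choose $q_v$ and $u_v$ with $|q_v|_v=e^{-y_v}$ and $\iota_vx=\langle u_v\rangle x_{q_v}$. Put $b_v=1/u_v \bmod p$. By Lemma \ref{tiny} and Proposition \ref{maps} (i),
\begin{equation}\label{locallog}
\LL_v(\kappa):=\eps(u_v)\,mp\sum_{\sigma\in\Sigma}\iota_v(\sigma\kappa)\sum_{z\in S(\sigma,b_v)}\frac{q_v^{n(z)}}{\iota_v\alpha(z)}
\end{equation}
is a logarithm of $\iota_v(\Phi_\kappa(x))$.

\medskip\noindent\emph{The global linear forms.}
Let $V$ be the set of close infinite places. Consider the $\OO_K$-linear map
\[
\ev\colon\OO_L\to A(F)/A(F)_{\mathrm{tors}}\oplus\C^V,\qquad\kappa\mapsto\big(\Phi_\kappa(x),(\LL_v(\kappa))_{v\in V}\big),
\]
where $\OO_K$ acts on the $v$th coordinate through $\iota_v$. We equip its image $\Gamma$ with the quadratic form $\hat h+\sum_{v\in V}|\cdot|^2$.

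By Northcott's theorem, the points of $A$ of degree at most $d$ either have $\hat h\gg1$ or are torsion of bounded order. If $\Phi_\kappa(x)$ is torsion, then each $\LL_v(\kappa)$ with $v\in V$ is therefore a period divided by a bounded integer. It follows that $\Gamma$ is a Euclidean lattice of $\OO_K$-rank $\rho\leq R$, whose non-zero vectors have length $\gg1$. On the other hand, $\ev(\kappa)$ has length at most $(p\|\kappa\|)^{O(1)}\mathsf h$. This follows from Lemma \ref{upperbound}, and from estimating \eqref{locallog} term by term using $y_v\geq1/p$.

By transference, there are $2\rho$ independent homomorphisms $\varphi\colon\Gamma\to\Z$ of norm $O(\rho)$. Each gives an $\OO_K$-linear form $\gamma\mapsto\varphi(\vartheta\gamma)-\overline\vartheta\varphi(\gamma)$ with values in $\OO_K$. These forms are independent over $\Q$, so $\rho$ of them form a $K$-basis of the dual of $\Gamma\otimes\Q$. Compose these with $\ev$ and apply Lemma \ref{traceforms}. As $\rho\leq\#\Sigma\ll p$, we obtain $K$-linearly independent elements
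\[
w_1,\ldots,w_\rho\in\OO_L\quad\text{with}\quad\|w_k\|\leq B:=p^{O(1)}\mathsf h,
\]
such that the forms $\Tr_{L/K}(w_k\,\cdot\,)$ span the $K$-linear forms on $L$ that factor through $\ev$.

\medskip\noindent\emph{The local estimate.}
Let $v$ be close. Take $\sigma_*$ and $z_*$ as in Lemma \ref{counting} (ii) for $b=b_v$, and define
\[
U_\sigma=\sum_{z\in S(\sigma,b_v)}\iota_v\!\left(\frac{\alpha(z_*)}{\alpha(z)}\right)q_v^{\,n(z)-1}.
\]
By Lemma \ref{counting} (i) and (iii), and since $n-1\geq n/2$ for $n\geq Y$, the terms with $n(z)\geq Y$ have total absolute value
\[
\ll\sum_{n\geq Y}p^2n^2e^{-ny_v/2}\leq p^2e^{-3Yy_v/8}\sum_{n\geq1}n^2e^{-n/(8p)}\ll p^{5-c_3/8}\,e^{-Yy_v/4}.
\]
We choose $c_3$ so that this total is at most $\frac12e^{-Yy_v/4}$. Since $Y\leq p/2$, we find that
\begin{equation}\label{Ubounds}
|U_{\sigma_*}|_v\geq\tfrac12,\qquad\text{and}\qquad|U_\sigma|_v\leq\tfrac12e^{-Yy_v/4}\ \text{ if $\sigma$ is not $b_v$-low}.
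\end{equation}

The form $\LL_v$ factors through $\ev$. For infinite $v$ this holds by definition, and for finite $v$ it holds because the logarithm vanishes on torsion. Moreover, $\LL_v(\kappa)$ is a non-zero constant times $\sum_\sigma\iota_v(\sigma\kappa)U_\sigma$. By the linear independence of embeddings, there are $\beta_1,\ldots,\beta_\rho\in\C_v$ with
\begin{equation}\label{span}
U_\sigma=\sum_{k=1}^\rho\beta_k\,\iota_v(\sigma w_k)\quad\text{for all }\sigma\in\Sigma.
\end{equation}
In particular $\rho\geq1$, unless no place is close, in which case \eqref{goal} follows from \eqref{closeplaces}.

For $J=(\sigma_1,\ldots,\sigma_\rho)\in\Sigma^\rho$, put $\Delta_J=\det(\sigma_iw_k)_{i,k}$. Let $B_v=\rho B$ for infinite $v$, and $B_v=1$ for finite $v$. At every place we have the trivial bound
\begin{equation}\label{trivial}
|\iota_v\Delta_J|_v\leq B_v^{\rho+1}.
\end{equation}
At a close place, \eqref{Ubounds} and \eqref{span} give $\max_k|\beta_k|_v\geq1/(2B_v)$. Cramer's rule, applied to the equations \eqref{span} indexed by $J$, gives
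\[
|\iota_v\Delta_J|_v\,\max_k|\beta_k|_v\leq B_v^{\rho}\,\max_i|U_{\sigma_i}|_v.
\]
We conclude that
\begin{equation}\label{small}
|\iota_v\Delta_J|_v\leq B_v^{\rho+1}e^{-Yy_v/4}\quad\text{if $v$ is close and no entry of $J$ is $b_v$-low}.
\end{equation}

\medskip\noindent\emph{The product formula.}
Since the $w_k$ are independent over $K$, some $\Delta_J$ is non-zero. Let $\mathcal J\subset\Sigma^\rho$ be the $G_K$-orbit of this $J$. Then $\Delta:=\prod_{J\in\mathcal J}\Delta_J$ is a non-zero element of $K\subset F$.

As $G_K$ is transitive on $\Sigma$, each coordinate of $J$ is uniformly distributed over $\Sigma$ when $J$ runs through $\mathcal J$. So for each close $v$, the proportion of $J\in\mathcal J$ with a $b_v$-low entry is at most $\rho/(2R)\leq1/2$. The product formula for $\Delta$, together with \eqref{trivial} and \eqref{small}, yields
\[
0=\frac1{\#\mathcal J}\sum_vd_v\log|\Delta|_v\leq(\rho+1)\log(\rho B)-\frac Y8\sum_{v\text{ close}}d_vy_v.
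\]
Combining this with \eqref{closeplaces} gives $h_\infty(E,C)\ll R\log(p\mathsf h)/Y$, which is \eqref{goal}.

By Remark \ref{symmetry}, the bound \eqref{goal} also holds for $(E',C')$. Lemma \ref{cuspheight}, applied to both pairs, now gives $\mathsf h\ll R^2\log(p\mathsf h)$. Since $R\ll p$, it follows that $\mathsf h\ll R^2\log p$. \qed

\section{Applying the theorem to isogenies}
\subsection{Isogeny characters, heights and ranks}
We collect three known results. The first is the classification of isogeny characters, due to Momose \cite{Mom95} and, in effective form, to Larson and Vaintrob \cite[Theorem 1]{LV14a}.

\begin{theorem}\label{classification}
Let $F$ be a number field. For $p$ larger than an effectively computable bound depending on $F$, every $p$-isogeny of elliptic curves over $F$ either has type $K$ for some $K\in\KK(F)$, or satisfies $\lambda^{12}=\chi_p^6$. If GRH holds, or if $F$ is quadratic, then the second case occurs for only finitely many $p$.
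\end{theorem}

For quadratic $F$, the last statement rests on Goldfeld's appendix to \cite{Maz78} and is ineffective.

In \cite{LV14a}, the first case is phrased as $\lambda^{12}=\psi^{12}$, with $\psi$ a character of some CM elliptic curve $A'/F$ whose CM field $K$ lies in $F$. This agrees with our formulation. Indeed, $H\subset K(j(A'))\subset F$, and the characters of $A'$ and $A_K$ differ by a character with values in $\OO_K^\times$. Moreover, a large $p$ cannot be inert in $K$, as then $\psi$ has order $p^2-1$ on inertia at $p$ and $\psi^{12}$ is not $\Fp$-valued.

The second result is the isogeny estimate of Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GR14}. We use the following special case. If a non-CM elliptic curve $E$ has a $p$-isogeny over a number field of degree at most $d$, then
\begin{equation}\label{isogenyestimate}
p\ll_d\big(1+h(j(E))\big)^2,
\end{equation}
with an effective constant.

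The third is the usual bound from descent.

\begin{lemma}\label{descent}
Let $F'\supset H$ have degree at most $d$ over $\Q$, and let $P$ be the product of the rational primes that ramify in $F'$. Then $\rk A_K(F')\ll_{K,d}\log 2P$, with an effective constant.
\end{lemma}
\begin{proof}
Complete $2$-descent over $F''=F'(A_K[2])$ bounds the rank by $2\dim_{\mathbb F_2}\mathrm{Cl}(F'')[2]+O(1)$. In bounded degree, the class number is at most a fixed power of the discriminant. The discriminant of $F''$ is at most $(2P)^{O(1)}$ in absolute value \cite[\S1]{Ser81}.
\end{proof}

\subsection{Arbitrary elliptic curves}
\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $C_p\subset E$ be the kernel of the isogeny, and suppose that $\lambda^{12}=\psi_\qq^{12}$. Put $\pp=\overline\qq$. Choose a cyclic subgroup $C_D\subset E$ of order $D$. Its field of definition $F_1$ has degree at most $D^2$ over $F$. Let $\nu$ be the character of $G_{F_1}$ on $E[Dp]/(C_D\oplus C_p)$. Since $\nu\equiv\chi_p/\lambda\bmod p$, the character
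\begin{equation}\label{xi}
\xi:=\eps(\nu)\,\nu\,\psi_\pp^{-1}\colon G_{F_1}\to\Fp^\times
\end{equation}
has order dividing $12$. Let $F'$ be the fixed field of its kernel.

Condition (1) of Theorem \ref{main} holds over $F'$. We apply that theorem with degree bound $12D^2d$, so that $R=12D^2d+\rk A_K(F')$. If condition (2) fails, then $R\gg p/\log p$. If it holds, then \eqref{isogenyestimate} gives $p^{1/2}\ll R^2\log p$. In both cases $R\gg p^{1/4}(\log p)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:honda}]
By Theorem \ref{classification}, we may assume that the isogeny has type $K$ for one of the finitely many $K\in\KK(F)$. Part (i) then follows from Theorem \ref{thm:rank}.

The field $F'$ constructed above lies in $F(E[Dp],A_K[p])$. So it ramifies only at primes dividing $pN_E$ and at primes in a finite set depending on $F$. By Lemma \ref{descent},
\[
p^{1/4}(\log p)^{-1/2}\ll_F\log p+\log 2N_E,
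\]
which implies (ii).
\end{proof}

\subsection{Elliptic curves with level structure}
A suitable level structure prevents $F'$ from ramifying at the bad primes of $E$. No conjecture on ranks is then required.

\begin{definition}
A positive multiple $M$ of $D$ is \emph{adapted to $K$} if
\begin{itemize}
\item[(a)] every integer $u$ with $(u-1)^2\equiv0\bmod M$ satisfies $u\equiv1\bmod D$, and
\item[(b)] neither $u^2+1\equiv0\bmod M$ nor $u^2+u+1\equiv0\bmod M$ has a solution.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:adapted}
Let $F$ be a number field and $M$ a positive integer. There is an effectively computable $c(F,M)$ such that the following statements hold for all primes $p>c(F,M)$.
\begin{itemize}
\item[(i)] If $M$ is adapted to $K$, then no non-CM elliptic curve over $F$ with an $F$-rational cyclic $M$-isogeny has a $p$-isogeny of type $K$.
\item[(ii)] If $\KK(F)$ is non-empty and $M$ is adapted to all of its members, then $X_0(Mp)(F)$ consists of cusps and CM points.
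\end{itemize}
\end{theorem}
\begin{proof}
Suppose that $E/F$ has a rational cyclic subgroup $C_M$ of order $M$ and a $p$-isogeny of type $K$, and does not have CM. In the proof of Theorem \ref{thm:rank}, choose $C_D\subset C_M$, so that $F_1=F$. We claim that the character $\xi$ in \eqref{xi} is unramified at every finite place $v\nmid 6Mp$ of good reduction for $A_K$.

First, some quadratic twist of $E$ is semistable at $v$. This is clear if $E$ has potentially multiplicative reduction. Otherwise, inertia acts on $E[M]$ through a cyclic group of automorphisms of the reduced curve, and preserves $C_M$. An automorphism of order $3$ or $4$ would act on $C_M$ by a solution of one of the congruences in (b). So this group lies in $\{\pm1\}$, and a quadratic twist has good reduction.

By Remark \ref{symmetry}, we may therefore assume that $E$ is semistable at $v$. Each element $g$ of inertia then satisfies $(g-1)^2=0$ on $E[Mp]$. This gives $\nu(g)\equiv1\bmod p$, and by (a) also $\nu(g)\equiv1\bmod D$. Since $\psi_\pp(g)=1$, the claim follows.

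Lemma \ref{descent} now gives $\rk A_K(F')\ll_{F,M}\log p$. Comparing with Theorem \ref{thm:rank} bounds $p$, and proves (i).

For (ii), represent a non-cuspidal point by a curve $E/F$ with a rational cyclic subgroup of order $Mp$. By (i) and Theorem \ref{classification}, we need only exclude $\lambda^{12}=\chi_p^6$. Fix $K\in\KK(F)$, and fix a place $v$ of $F$ of degree one above a prime $\ell\nmid 6M$. Then $\eps(\ell)=1$.

If $E$ has potentially multiplicative reduction at $v$, then $\lambda^{12}(\mathrm{Frob}_v)\in\{1,\ell^{12}\}$, so $p\mid\ell^6-1$. Otherwise, $E$ acquires good reduction over a totally ramified extension of $F_v$. A Frobenius eigenvalue $\beta$ of the reduction over $\mathbb F_\ell$ then satisfies $\beta^{12}\equiv\ell^6$ modulo a prime above $p$. As $|\beta|=\sqrt\ell$, this congruence is an equality when $p$ is large. The reduction is then supersingular, and $\beta^2=-\ell$ because $\ell\geq5$. But Frobenius preserves a cyclic subgroup of order $D$, so $-\ell$ is a square modulo $D$. This contradicts $\eps(-\ell)=-1$.
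\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}]
The integers $6$ and $9$ are adapted to $\Q(\sqrt{-3})$, and $8$ is adapted to $\Q(i)$. Apply Theorem \ref{thm:adapted} (ii).
\end{proof}

\subsection{Two examples}
\begin{example}
Theorem \ref{thm:families} applies to $X_0(6p)$ and $X_0(9p)$ over each field $\Q(\zeta_{3^n})$ with $n\geq1$, and to $X_0(8p)$ over $\Q(i)$ and $\Q(i,\sqrt{17})$. The CM points in its statement do occur. For instance, a curve with CM by $\Z[\sqrt{-3}]$ defined over $\Q(\sqrt{-3})$ has a cyclic $6p$-isogeny over that field for every $p\equiv1\bmod3$.
\end{example}

\begin{example}
Let $F$ be any number field, and let $A$ be the curve $y^2=x^3-x$. Suppose that a non-CM curve $E/F$ has a rational cyclic $8$-isogeny, and that $E[p]\simeq A[p]$ as $G_F$-modules for a prime $p\equiv1\bmod4$. Then $E$ has a $p$-isogeny of type $\Q(i)$ over $F(i)$. By Theorem \ref{thm:adapted} (i), $p$ is effectively bounded in terms of $F$. This is a case of the Frey--Mazur conjecture over an arbitrary number field.
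\end{example}

\end{document}
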